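\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\conf}{conf}

\title{Multicolor Ramsey numbers via projective flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k\ge1$ and $s_1,\ldots,s_k\ge3$ be fixed, and put $S=\sum_{i=1}^k(s_i-2)$. We prove, unconditionally, that
\[
\Omega\Big(\frac{t^{S+1}}{\log^S t\,(\log\log t)^{2S}}\Big)\le r(s_1,\ldots,s_k,t)\le O\Big(\frac{t^{S+1}}{\log^S t}\Big)
\]
as $t\to\infty$. The upper bound is due to He and Wigderson, whose conditional lower bound had $\log^{2S}t$ in the denominator. The logarithmic exponent was previously known for $k=1$ and for $s_1=\cdots=s_k=3$. For $k=1$ and $s_1\ge4$, our result reduces the gap between the best bounds from $(\log t)^{o(1)}$ to a fixed power of $\log\log t$.
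\end{abstract}

\section{Introduction}

The Ramsey number $r(s_1,\ldots,s_k)$ is the least $N$ for which every $k$-coloring of the edges of $K_N$ contains, for some $i$, a copy of $K_{s_i}$ in color $i$. We study $r(s_1,\ldots,s_k,t)$ when $s_1,\ldots,s_k\ge3$ are fixed and $t\to\infty$, and we write $S=\sum_{i=1}^k(s_i-2)$ throughout.

For two colors, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that $r(s,t)=O(t^{s-1}/\log^{s-2}t)$, and Kim \cite{Kim} showed that this is tight for $s=3$. Mubayi and Verstra\"ete \cite{MuVe} derived the lower bound $\Omega(t^{s-1}/\log^{2s-4}t)$ from the conjectured existence of optimal $K_s$-free pseudorandom graphs. That bound was proved unconditionally by Mattheus and Verstra\"ete \cite{MaVe} for $s=4$ and by Brada\v c \cite{Br} for all $s$. A finer analysis of Brada\v c's construction then gave the logarithmic exponent.

\begin{theorem}\label{thm:two}
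(OpenAI \cite{O5,O6} for $s\ge5$; deduced for $s=4$ by Chen \cite{Ch} and by Lin and Zhang \cite{LZ}.) For fixed $s\ge4$ and $\varepsilon>0$ and all large $t$,
\[
r(s,t)\ge \frac{t^{s-1}}{(\log t)^{s-2+\varepsilon}}.
\]
\end{theorem}

For more colors, He and Wigderson extended the work of Alon and R\"odl \cite{AlRo} on $r(3,\ldots,3,t)$ to arbitrary clique sizes.

\begin{theorem}\label{thm:HW}
(He and Wigderson \cite{HW}.) For fixed $s_1,\ldots,s_k\ge3$ we have $r(s_1,\ldots,s_k,t)=O(t^{S+1}/\log^St)$. If weakly optimal $K_{s_i}$-free pseudorandom graphs of every order exist for each $i$, then also $r(s_1,\ldots,s_k,t)=\Omega(t^{S+1}/\log^{2S}t)$.
\end{theorem}

We will not need the definition of weak optimality. Brada\v c's graphs can take the place of the pseudorandom graphs in this theorem, but a gap of $\log^St$ remains. It was recently closed when all the fixed cliques are triangles.

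\begin{theorem}\label{thm:ACM}
(Andrades, Campos and Morris \cite{ACM}.) If $s_1=\cdots=s_k=3$, then $r(s_1,\ldots,s_k,t)=\Theta(t^{k+1}/\log^kt)$.
\end{theorem}

Our main result is that the upper bound in Theorem~\ref{thm:HW} is always tight up to a power of $\log\log t$.

\begin{theorem}\label{thm:main}
For all $k\ge1$ and $s_1,\ldots,s_k\ge3$,
\[
\Omega\Big(\frac{t^{S+1}}{\log^S t\,(\log\log t)^{2S}}\Big)\le r(s_1,\ldots,s_k,t)\le O\Big(\frac{t^{S+1}}{\log^S t}\Big),
\]
with implicit constants depending only on $S$.
\end{theorem}

The case $k=1$ strengthens Theorem~\ref{thm:two}. For example, it gives $r(4,t)=\Omega\big(t^3/(\log^2t\,(\log\log t)^4)\big)$. We do not remove the $\log\log t$ factors, so Theorem~\ref{thm:ACM} remains stronger when every $s_i$ equals $3$.

We superimpose random blowups of Brada\v c's construction, in the manner of \cite{AlRo,HW}. Let $\cP$ and $\cP^*$ be the sets of points and hyperplanes of the projective space $PG(d,q)$, and write $a\perp b$ if the point $a$ lies on the hyperplane $b$.

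\begin{definition}
A \emph{flag} is a pair $(a,b)\in\cP\times\cP^*$ with $a\perp b$. An ordered pair of flags $(a,b),(a',b')$ is a \emph{conflict} if $a\perp b'$ and $a'\not\perp b$. A sequence of flags $X_1,\ldots,X_\ell$ is \emph{consistent} if no pair $X_u,X_v$ with $u<v$ is a conflict.
\end{definition}

Conflicts will be edges, so consistent sequences are independent sets. Our starting point is the following form of Brada\v c's counting argument \cite{Br}.

\begin{lemma}\label{lem:finger}
For each $d\ge2$ there is $C_0\ge1$ such that the following holds for large $q$. To every consistent sequence $X_1,\ldots,X_\ell$ one can assign a set $I\subseteq[\ell]$ with $|I|\le C_0q\log q$, so that each $X_u$ with $u\notin I$ lies in a set of at most $C_0q^d$ flags determined by $u$, $I$ and $(X_i)_{i\in I}$.
\end{lemma}

There are $\exp(O(q\log^2q))$ choices for the \emph{fingerprint} $(X_i)_{i\in I}$, and this is where the extra logarithms arise. We follow the strategy of \cite{O5,O6}, which repeatedly replaces a description of the sequence by a cheaper one. From those papers we also take the entropy reduction to pairs of point and hyperplane sets with few incidences, the division into two cases behind Lemma~\ref{lem:struct}, the sampling test of Lemma~\ref{lem:transfer}, the use of projections, and the binary subdivision in Lemma~\ref{lem:chain}. None of their results is assumed.

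The main new ingredient is Lemma~\ref{lem:pair}. It describes such a sparse pair without the loss of a small power of $\log q$ incurred in \cite{O6}, and its proof uses mutual information and a truncated second moment in place of the polynomial method. We also give an iteration that handles all colors at once and runs for about $\log\log q$ stages while keeping half of the sequence.

Section~\ref{sec:proof} contains the proof of the lower bound in Theorem~\ref{thm:main}. The upper bound is the first part of Theorem~\ref{thm:HW}. Lemma~\ref{lem:finger} and two routine sampling lemmas are proved in the appendices.

\section{The Proof}\label{sec:proof}

Let $d\ge2$ be fixed, let $q$ be a large prime, and put $\lambda=\log\log q$. Logarithms are natural. Until Section~\ref{sec:end}, constants depend only on $d$, and $o(1)$ refers to $q\to\infty$, uniformly in all other parameters. Most of our work goes into the following lemma.

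\begin{lemma}\label{lem:main}
There are constants $C_1,\theta>0$ such that for every $\Delta\ge1$ there is a family $\cC(\Delta)$ of sets of flags with the following properties.
\begin{enumerate}
\item $\log|\cC(\Delta)|=O(\lambda(\Delta+\lambda)q\log q)$, and $|F|\le e^{O(\Delta+\lambda)}q^d$ for all $F\in\cC(\Delta)$.
\item If $\ell\ge C_1\lambda q\log q$ and $B_1,\ldots,B_\ell$ are sets of at most $C_0q^d$ flags, then at most $(C_0q^de^{-\Delta})^\ell$ consistent sequences in $B_1\times\cdots\times B_\ell$ have fewer than $\theta\ell$ terms in every $F\in\cC(\Delta)$.
\end{enumerate}
\end{lemma}

\subsection{Preliminaries}

Every statement below has a dual, obtained by exchanging $\cP$ and $\cP^*$. Dimensions of subspaces are vector space dimensions, so a subspace of dimension $j$ has at most $2q^{j-1}$ points. The number of flags lies between $q^{2d-1}$ and $4q^{2d-1}$. We write $a^\perp$ for the set of hyperplanes through $a$, and $E^\perp$ for the set of hyperplanes containing a subspace $E$.

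For a distribution $\mu$, the notation $\mu\le x$ means that every atom has mass at most $x$. Let $\inc(\mu,\nu)$ be the probability that $a\perp b$ for independent $a\sim\mu$ and $b\sim\nu$. For distributions $Q,Q'$ on flags, let $\conf(Q,Q')$ be the probability that independent samples from $Q$ and $Q'$, in this order, form a conflict.

Let $p=|a^\perp|/|\cP^*|=(1-o(1))/q$, noting that $p<1/q$, and define the matrix $M(a,b)=\mathbf 1_{a\perp b}-p$. The number of hyperplanes through one point exceeds the number through two distinct points by exactly $q^{d-1}$. This gives the standard estimate (see \cite{AK})
\begin{equation}\label{eq:norm}
\|Mf\|_2^2\le q^{d-1}\|f\|_2^2\quad\text{for all } f:\cP^*\to\mathbb R.
\end{equation}
Thus, for distributions $\mu\le1/\sigma$ on $\cP$ and $\nu\le1/\tau$ on $\cP^*$, and sets $A\subseteq\cP$ and $B\subseteq\cP^*$,
\begin{gather}
|\{a:\nu(a^\perp)\le 1/(2q)\}|\le 5q^{d+1}/\tau,\label{eq:poor}\\
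\inc(\mu,\nu)\le1/(4q)\ \Longrightarrow\ \sigma\tau\le10q^{d+1},\label{eq:product}\\
A\times B\text{ contains at most }|A||B|/q+\sqrt{q^{d-1}|A||B|}\text{ flags}.\label{eq:flags}
\end{gather}
Here (\ref{eq:product}) follows from (\ref{eq:poor}) and Markov's inequality.

Suppose two random variables have joint law $P$, product of marginals $\Pi$, and mutual information $\iota$. It is standard that $\sum(\sqrt P-\sqrt\Pi)^2\le\iota$. Using also $P-\Pi=2\sqrt\Pi(\sqrt P-\sqrt\Pi)+(\sqrt P-\sqrt\Pi)^2$ and Cauchy--Schwarz, we obtain
\begin{gather}
P(E)=0\ \Longrightarrow\ \Pi(E)\le\iota,\label{eq:null}\\
|\E_Pf-\E_\Pi f|\le2\sqrt{\iota\,\E_\Pi f^2}+\iota\|f\|_\infty.\label{eq:info}
\end{gather}
We will twice make $\iota$ small by conditioning on other samples, a technique known as correlation rounding (see e.g.\ \cite{RT}).

In the next lemmas, some data are \emph{known} and others are \emph{hidden}. We can \emph{guess} an object \emph{at cost $c$} if there is a random object, whose law depends only on the known data, which has the required properties with probability at least $e^{-c}$ for every admissible value of the hidden data. Our objects range over finite sets. We use three facts.
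\begin{itemize}
\item[(G1)] Costs add over successive guesses. An earlier guess may be treated as known and correct.
\item[(G2)] By the minimax theorem, it suffices to show that for every finitely supported distribution on the admissible hidden data, some fixed object is correct with probability at least $e^{-c}$.
\item[(G3)] If a hidden distribution $\nu$ is supported on a known set $V$ and $\nu\le R/|V|$, then we may use $m$ independent samples from $\nu$ at cost $m\log R$. Indeed, replacing them by uniform samples from $V$ multiplies the probability of any event by at least $R^{-m}$.
\end{itemize}

The following two lemmas are proved in Appendix~\ref{apx:sample}.

\begin{lemma}\label{lem:cut}
Fix $0<c\le1/2$ and let $C$ be large in terms of $c$. Let $0<\rho\le1/2$ and let $\nu$ be a distribution on $\cP^*$. Draw a Poisson number of samples from $\nu$, with mean $m=Cq\log(1/\rho)$, and say that a point \emph{survives} if it lies on at most $cm/(2q)$ of them.
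\begin{enumerate}
\item A point with $\nu(a^\perp)\le c/(4q)$ survives with probability at least $1-\rho$.
\item A point with $\nu(a^\perp)>c/q$ survives with probability at most $\rho$.
\item If $\rho\ge q^{-1/2}$, then with probability $1-o(1)$, every line $L$ with $\nu(L^\perp)\le c/(4q)$ contains at most $3\rho q$ survivors $a$ with $\nu(a^\perp)>c/q$.
\end{enumerate}
\end{lemma}

With probability $1-o(1)$ there are at most $2m$ samples, so (G3) applies to this experiment.

\begin{lemma}\label{lem:transfer}
Fix $\gamma>0$. Suppose we know $\tau$, $R\ge2$, $G\ge\log q$, and sets $U\subseteq\cP$, $V\subseteq\cP^*$ with $|U|\le Gq^{d+1}/\tau$ and $|V|\le R\tau$. Hidden are a distribution $\nu\le1/\tau$ with $\nu(V)\ge\gamma$ and at most $\log q$ distributions $\xi$ on $\cP$. At cost $O_\gamma(q\log R\log G)$ we can guess $U'\subseteq U$ such that $|U'|\le6q^{d+1}/(\gamma\tau)$ and, for each $\xi$,
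\[
\xi(U\setminus U')\le\frac{8q}{\gamma}\inc(\xi,\nu)+\frac1{\log q}.
\]
\end{lemma}

\subsection{Sparse pairs}

We show that a pair of distributions which nearly attains the bound (\ref{eq:product}) is cheap to locate.

\begin{lemma}\label{lem:pair}
There is $c_d>0$ such that the following holds. Suppose we know $\sigma,\tau,K,G$ and sets $U_0\subseteq\cP$, $V_0\subseteq\cP^*$ with
\[
\sigma\tau=q^{d+1}/K,\qquad G\ge K\ge\log q,\qquad |U_0|\le G\sigma,\qquad|V_0|\le G\tau.
\]
Hidden are distributions $\mu\le1/\sigma$ on $U_0$ and $\nu\le1/\tau$ on $V_0$ with $\inc(\mu,\nu)\le c_d/q$. At cost $O(q\log K\log G)$ we can guess sets $U,V$ with $|U|=O(K\sigma)$, $|V|=O(K\tau)$ and $\mu(U),\nu(V)\ge1/2$.
\end{lemma}

\begin{proof}
We induct on $d$, taking $c_d=10^{-8}40^{-d}$. The induction hypothesis is used only when $d\ge4$. Since $\sigma,\tau\le2q^d$, we have $\sigma,\tau\ge q/(2K)$.

Call $A\subseteq\cP$ \emph{winning} if $|A|\le K^{O(1)}\sigma$ and $\mu(A)\ge1/300$, and define winning subsets of $\cP^*$ dually. It suffices to guess one winning set. Indeed, given such an $A$, the dual of Lemma~\ref{lem:transfer} with $\xi=\nu$ yields the required $V\subseteq V_0$. Then Lemma~\ref{lem:transfer} with $\xi=\mu$ yields $U\subseteq U_0$. If $K$ exceeds a fixed positive power of $q$, then $U_0$ is winning, so we may assume that $K\le q^{1/100}$.

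\medskip\noindent\emph{Step 1: projection.} We first guess $U\subseteq U_0$ and $V\subseteq V_0$ with
\begin{equation}\label{eq:start}
\mu(U),\nu(V)\ge1/4,\qquad\min(|U|/\sigma,|V|/\tau)\le K^2q.
\end{equation}
For this step, assume by symmetry that $\sigma\le\tau$. If $\tau\ge q^{d-1}/K$, which always holds when $d\le3$, then $(U_0,V_0)$ will do. Otherwise $d\ge4$ and $q^2\le\sigma\le\tau\le q^{d-1}$.

For $z\in\cP$, let $\mu_z$ be the image of $\mu|_{\cP\setminus\{z\}}$ under projection from $z$ to $PG(d-1,q)$. The hyperplanes of this quotient are the elements of $z^\perp$. If $z$ is uniformly random, two distinct points are identified with probability at most $2q^{1-d}$, so $\E\|\mu_z\|_2^2\le3/\sigma$. By (\ref{eq:poor}) and Markov's inequality, some $z$ satisfies
\begin{gather*}
\nu(z^\perp)\ge1/(2q),\qquad|V_0\cap z^\perp|\le10|V_0|/q,\qquad\|\mu_z\|_2^2\le30/\sigma,\\
(\mu\times\nu)\{(a,b):a\perp b,\ z\perp b\}\le10c_d/q^2.
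\end{gather*}
Guess $z$ at cost $O(\log q)$. The atoms of $\mu_z$ of mass at most $100/\sigma$ have total mass at least $1/2$. Condition $\mu_z$ on these atoms and $\nu$ on $z^\perp$. The resulting pair has incidence probability at most $40c_d/q$, so induction applies with parameters $\sigma/200$, $\tau/(2q)$, $400K$ and $400G$. Let $U$ be the preimage in $U_0$ of the point set obtained, and let $V=V_0$. Then $|U|=O(qK\sigma)$ and (\ref{eq:start}) holds.

\medskip\noindent\emph{Step 2: cutting.} Put $c=10^{-4}$, $\rho=K^{-20}$, $h=\sigma/q^2$ and $\kappa=qh/K^5$. Define the hidden sets
\[
Y=\{a:\nu(a^\perp)\le c/q\},\qquad Z=\{b:\mu(b^\perp)\le c/q\}.
\]
Then $\mu(Y),\nu(Z)\ge1-10^{-4}$, while $|Y|\le5K\sigma$ and $|Z|\le5K\tau$ by (\ref{eq:poor}). Call an ordered pair $(b,b')$, possibly with $b=b'$, \emph{$U$-rich} if $|U\cap b^\perp\cap b'^\perp|>\kappa$, and set
\[
\Lambda(U,V)=\frac1h\sum_{\substack{(b,b')\in V^2\\ U\text{-rich}}}\nu(b)\nu(b')\,|(U\setminus Y)\cap b^\perp\cap b'^\perp|.
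\]
Define $\Lambda^*(U,V)$ dually, with $\tau$ in place of $\sigma$ in $h$ and $\kappa$. Neither quantity increases when $U$ or $V$ shrinks. Call either of them \emph{settled} if it is at most $1/K$.

To \emph{cut} $(U,V)$, apply Lemma~\ref{lem:cut} to $\nu$ and its dual to $\mu$, and keep only the survivors in $U$ and $V$. By (G3) this costs $O(q\log K\log G)$. By Lemma~\ref{lem:cut} and Markov's inequality, the following hold with probability $1-o(1)$.
\begin{itemize}
\item The masses $\mu(U)$ and $\nu(V)$ fall by at most $10^{-3}$.
\item Each of $|U\setminus Y|$, $|V\setminus Z|$, $\Lambda$ and $\Lambda^*$ is multiplied by at most $K^{-19}$. For $\Lambda$, write the old value as a sum of weights over $a\in U\setminus Y$. The new value is at most the weight of the survivors.
\item The new pair is \emph{thin}: every line $L\subseteq\cP$ with $\nu(L^\perp)\le c/(4q)$ contains at most $3\rho q$ points of $U\setminus Y$, and dually.
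\end{itemize}
In particular, after one cut, (\ref{eq:start}) gives
\begin{equation}\label{eq:gap}
\min(|U|/\sigma,|V|/\tau)\le q/K^{10}.
\end{equation}

\begin{claim}
Suppose that $(U,V)$ is known and thin, satisfies (\ref{eq:gap}), and has $\mu(U),\nu(V)\ge1/100$. Suppose we also know which of $\Lambda(U,V)$, $\Lambda^*(U,V)$ are settled. At cost $O(q\log G)$ we can guess one of the following, along with which alternative holds:
\begin{enumerate}
\item a winning set;
\item sets $A\subseteq U$ and $B\subseteq V$ with $\mu(A)\ge\mu(U)/3$ and $\nu(B)\ge\nu(V)/3$, such that one of $\Lambda,\Lambda^*$ is unsettled at $(U,V)$ and is at most $K^2$ at $(A,B)$.
\end{enumerate}
\end{claim}

The claim implies the lemma. Guess which quantities are settled, at cost $\log4$, and apply it. In the second alternative, cutting $(A,B)$ settles one more of $\Lambda,\Lambda^*$, and we repeat. By the third application we must obtain a winning set, and until then both masses stay above $1/100$.

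\medskip\noindent\emph{Step 3: proof of the claim.} By (G2), we may regard $(\mu,\nu)$ as random with a known distribution. Let $\mu'=\mu(\cdot\mid U)$ and $\nu'=\nu(\cdot\mid V)$. Given $(\mu,\nu)$, draw independent samples $X_i=(a_i,b_i)$ from $\mu'\times\nu'$. By exchangeability,
\[
I(X_{m+1};X_{m+2}\mid X_{\le m})=H(X_{m+1}\mid X_{\le m})-H(X_{m+2}\mid X_{\le m+1}).
\]
These terms telescope, so for some $m<q$ the left side is $O((\log q)/q)$. With probability at least $1/2$, the value of $X_{\le m}$ is such that the mutual information given that value is at most $K^2/q$. Condition on such a value from now on. We will determine from it an output which is correct with conditional probability $1-o(1)$. This suffices, because the $m$ samples cost $O(q\log G)$ by (G3).

Let $\bar\mu=\E\mu'$ and $\bar\nu=\E\nu'$. Let $g$ be the least number for which
\[
\bar\mu\{a:\bar\mu(a)\ge1/(g\sigma)\}\ge1/2\quad\text{or}\quad\bar\nu\{b:\bar\nu(b)\ge1/(g\tau)\}\ge1/2.
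\]
By (\ref{eq:gap}), $g\le2q/K^{10}$. By symmetry, assume that the first inequality holds. Put $A=\{a:\bar\mu(a)\ge1/(g\sigma)\}$, so that $|A|\le g\sigma$. Applying (\ref{eq:info}) to $(a_{m+1},a_{m+2})$ and the indicator of $A^2$ shows that $\mu'(A)$ has variance $O(K/\sqrt q)$. The same holds for the $\nu'$-mass of any fixed set. If $g\le K^{30}$, then $A$ is winning with probability $1-o(1)$, so assume that $g>K^{30}$.

Let $B$ consist of those $b\in V$ for which
\[
\bar\nu(b)\le1/(g\tau),\qquad\Pr[b\in Z]\le\rho,\qquad|A\cap b^\perp|\le2g\sigma/q.
\]
By the minimality of $g$, the first condition holds on a set of $\bar\nu$-mass at least $1/2$. The second excludes at most $5K\tau/\rho$ hyperplanes, and the third excludes at most $K\tau/g$ by (\ref{eq:norm}). Hence $\bar\nu(B)\ge1/2-o(1)$, and
\begin{equation}\label{eq:mass}
\Pr[\mu'(A)\ge1/3\text{ and }\nu'(B)\ge1/3]=1-O(K/\sqrt q).
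\end{equation}

Let $P=\E[\nu'\times\nu']$ be the law of $(b_{m+1},b_{m+2})$, and let $\Pi=\bar\nu\times\bar\nu$. Call $(b,b')\in B^2$ \emph{exceptional} if $b=b'$ or if $\mu(b^\perp\cap b'^\perp)>c/(4q)$ with probability more than $1/2$. We show that
\begin{equation}\label{eq:exc}
\Pi(\text{exceptional})=O(K/(gq)).
\end{equation}
The diagonal contributes at most $1/(g\tau)\le2K/(gq)$. Now fix any possible $\mu$. By (\ref{eq:norm}), only $O(K\tau/q^2)$ hyperplanes $b$ have $\mu(b^\perp)>c/8$. For any other $b$, applying (\ref{eq:norm}) to $\mu|_{b^\perp}$ shows that $O(K\tau\mu(b^\perp))$ hyperplanes $b'$ have $\mu(b^\perp\cap b'^\perp)>c/(4q)$. Also by (\ref{eq:norm}),
\[
\sum_{b\in B}\bar\nu(b)\mu(b^\perp)\le p+\sqrt{q^{d-1}/(g\sigma\tau)}\le2/q.
\]
So for each $\mu$, the pairs in $B^2$ with $\mu(b^\perp\cap b'^\perp)>c/(4q)$ have $\Pi$-mass $O(K/(gq))$. Averaging over $\mu$ proves (\ref{eq:exc}).

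If $(b,b')\in B^2$ is not exceptional, then the line $L\subseteq\cP^*$ through $b$ and $b'$ satisfies
\begin{equation}\label{eq:line}
|L\cap B|=O(\rho q).
\end{equation}
Indeed, thinness gives $|(L\cap B)\setminus Z|\le3\rho q$ with probability at least $1/2$, and $|L\cap B\cap Z|\le4\rho(q+1)$ with probability at least $3/4$. Some outcome satisfies both.

Define $W(b,b')=\sum_{a\in A}M(a,b)M(a,b')$ on $B^2$, and $W=0$ elsewhere. On $B^2$,
\begin{equation}\label{eq:W}
W(b,b')=|A\cap b^\perp\cap b'^\perp|+O(gh)=|A\cap b^\perp\cap b'^\perp|+o(\kappa).
\end{equation}
There we also have $W(b,b')=\phi_b(b')-p\psi(b')$, where $\phi_b=M^{\mathsf T}\mathbf 1_{A\cap b^\perp}$ and $\psi=M^{\mathsf T}\mathbf 1_A$. By (\ref{eq:norm}), $\|\phi_b\|_2^2\le2q^{d-2}g\sigma$ and $\|p\psi\|_2^2\le q^{d-3}g\sigma$. For each line $L$ through $b$, the function $\phi_b$ is constant on the $q$ elements of $L\setminus\{b\}$. So by (\ref{eq:line}), the $b'\in B$ with $(b,b')$ not exceptional account for an $O(\rho)$ fraction of $\|\phi_b\|_2^2$. Since $\bar\nu\le1/(g\tau)$ on $B$ and $q^{d-2}\sigma/\tau=Kqh^2$, it follows that
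\begin{equation}\label{eq:second}
\E_\Pi W^2=O(Kqh^2),\qquad\E_\Pi[W^2;\text{ not exceptional}]=O(K^{-19}qh^2).
\end{equation}
Moreover, $0\le\E_\Pi W\le\|M(\bar\nu\mathbf 1_B)\|_2^2\le Kh/g$.

Let $f$ be obtained from $W$ by setting it to zero on $A$-rich pairs. By (\ref{eq:W}), $|f|\le2\kappa$, and $W\ge\kappa/2$ on the $A$-rich pairs of $B^2$. Treating exceptional and other pairs separately, (\ref{eq:exc}) and (\ref{eq:second}) give
\begin{align*}
\E_\Pi f^2&=O\big(K^{-19}qh^2+\kappa^2K/(gq)\big)=O(K^{-19}qh^2),\\
0\le\E_\Pi(W-f)&=O\Big(K^{-19}qh^2/\kappa+\sqrt{Kqh^2\cdot K/(gq)}\Big)=O(K^{-14}h).
\end{align*}
Hence $\E_\Pi f=o(h)$. Now (\ref{eq:info}), with $\iota\le K^2/q$, gives $\E_Pf=o(h)$.

For $a\in A$, let $v(a)=(\nu'(B\cap a^\perp)-p\nu'(B))^2$, and let $w(a)$ be the $(\nu'\times\nu')$-mass of the $A$-rich pairs in $(B\cap a^\perp)^2$. By (\ref{eq:W}),
\begin{equation}\label{eq:balance}
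\E\sum_{a\in A}v(a)=\E_PW=(1+o(1))\,\E\sum_{a\in A}w(a)+o(h).
\end{equation}
The left side is $O(q^{d-1}/\tau)=O(Kh)$ by (\ref{eq:norm}). Since
\[
\Lambda(A,B)=\frac{\nu(V)^2}{h}\sum_{a\in A\setminus Y}w(a),
\]
we get $\E\Lambda(A,B)=O(K)$. So $\Lambda(A,B)\le K^2$ with probability $1-o(1)$.

It remains to check that $\Lambda(U,V)$ is unsettled. For $a\in A\cap Y$ we have $\nu'(a^\perp)\le1/(100q)$, and so $w(a)\le10^{-4}/q^2$. On the event in (\ref{eq:mass}), we also have $v(a)\ge1/(10q^2)$ for these $a$, and $|A\cap Y|\ge\sigma\mu(A\cap Y)\ge\sigma/400$. As $|Y|\le5K\sigma$ always,
\[
\E\sum_{a\in A\cap Y}\big(v(a)-2w(a)\big)\ge\Omega(h)-O(K^2h/\sqrt q)=\Omega(h).
\]
With (\ref{eq:balance}), this forces $\E\sum_{a\in A\setminus Y}w(a)=\Omega(h)$. Thus $\E\Lambda(U,V)\ge\E\Lambda(A,B)=\Omega(1)$. Whether $\Lambda(U,V)$ is settled is part of the known data, so it is unsettled for every outcome. This proves the claim, and with it the lemma.
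\end{proof}

\subsection{Chains of sparse pairs}

A consistent sequence gives rise to many sparse pairs, one for each place at which it can be split. We locate each of them inside the sets already found for its neighbors.

\begin{lemma}\label{lem:chain}
Suppose we know $n\le\log q$, $K\ge\log q$ and numbers $\sigma_w,\tau_w$ with $\sigma_w\tau_w=q^{d+1}/K$ for $w\in[n]$. Hidden are distributions $\mu_w\le1/\sigma_w$ on $\cP$ and $\nu_w\le1/\tau_w$ on $\cP^*$ with $\inc(\mu_u,\nu_w)\le10^{-4}/(\lambda q)$ whenever $u\le w$. At cost
\[
O\big(\lambda q\log K\,(\log q+n\log K)\big)
\]
we can guess sets $U_w,V_w$ with $|U_w|\le K^2\sigma_w$, $|V_w|\le K^2\tau_w$ and $\mu_w(U_w),\nu_w(V_w)\ge0.99$ for all $w$.
\end{lemma}

\begin{proof}
Put $\sigma_0=q/K$, $\tau_0=\sigma_{n+1}=q^d$, $U_{n+1}=\cP$ and $V_0=\cP^*$. By (\ref{eq:product}) and the bounds $\sigma_w,\tau_w\le2q^d$,
\begin{equation}\label{eq:mono}
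\sigma_u\le10K\sigma_w\qquad(0\le u\le w\le n+1).
\end{equation}
Start with the interval $[0,n+1]$. In each round, split every current interval $[u,v]$ with $v-u\ge2$ at $w=\lfloor(u+v)/2\rfloor$, and guess $U_w$ and $V_w$. There are at most $2\lambda$ rounds. Let $\varepsilon=1/(200\lambda)$. We ensure that sets guessed in round $j$ satisfy $\mu_i(U_w)\ge1-j\varepsilon$ for all $i\le w$, and $\nu_i(V_w)\ge1-j\varepsilon$ for all $i\ge w$.

To split $[u,v]$, apply Lemma~\ref{lem:pair} to $\mu_w(\cdot\mid U_v)$ and $\nu_w(\cdot\mid V_u)$, with parameters $\sigma_w/2$, $\tau_w/2$, $4K$ and $G=K^6\sigma_v/\sigma_u$. Its size hypotheses follow from (\ref{eq:mono}). We obtain sets of sizes $O(K\sigma_w)$ and $O(K\tau_w)$, with $\mu_w$-mass and $\nu_w$-mass at least $1/4$ respectively. Now apply Lemma~\ref{lem:transfer} to $U_v$ and the second of these sets, with $\nu=\nu_w$ and with $\xi$ ranging over $\mu_1,\ldots,\mu_w$. This gives $U_w\subseteq U_v$ of size at most $24K\sigma_w$, with $\mu_i(U_v\setminus U_w)\le32\cdot10^{-4}/\lambda+1/\log q\le\varepsilon$ for $i\le w$. Obtain $V_w\subseteq V_u$ dually. The cost of the split is $O(q\log K\log G)$.

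In each round the current intervals partition $[0,n+1]$, so the numbers $\log(\sigma_v/\sigma_u)$ sum to $\log(Kq^{d-1})$. Each of them is at least $-\log(10K)$ by (\ref{eq:mono}). Hence the values of $\log G$ used in one round sum to $O(\log q+n\log K)$, as required.
\end{proof}

\subsection{Containers for flags}

Having few conflicts does not force few incidences, since $a\perp b'$ is allowed when $a'\perp b$ as well. The next lemma deals with this.

\begin{lemma}\label{lem:struct}
There are constants $\delta,\eta,\theta_0>0$ such that the following holds. Let $K$ be known, with $\log q\le K\le q^\delta$, and let $n=\lfloor\log q/\log K\rfloor$. Hidden are distributions $Q_1,\ldots,Q_n\le K/q^d$ on flags with $\conf(Q_u,Q_w)\le\eta/(\lambda q)$ for $u<w$. At cost $O(\lambda q\log q\log K)$ we can guess a set $F$ of at most $K^{O(1)}q^d$ flags with $\sum_wQ_w(F)\ge\theta_0n$.
\end{lemma}

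\begin{proof}
The implicit constants below do not depend on $\delta$ and $\eta$, which we take sufficiently small. In particular, $n$ is at least any desired constant. Write $\mu_w,\nu_w$ for the marginals of $Q_w$.

For multiples $\alpha,\beta\in[0,d+1]$ of $0.1$, say that $(a,b)$ has type $(\alpha,\beta)$ at $w$ if $q^{-\alpha-0.1}<\mu_w(a)\le q^{-\alpha}$ and $q^{-\beta-0.1}<\nu_w(b)\le q^{-\beta}$. Flags with no type have mass $o(1)$. So some type has $Q_w$-mass $\Omega(1)$ for $n'=\Omega(n)$ indices $w$. Keep only these indices, renumber them in order, and condition each $Q_w$ on this type. For the new distributions and their marginals,
\[
Q_w\le O(K/q^d),\quad\conf(Q_u,Q_w)=O(\eta/(\lambda q)),\quad\mu_w\le O(q^{-\alpha}),\quad\nu_w\le O(q^{-\beta}),
\]
and the supports of $\mu_w$ and $\nu_w$ have sizes at most $q^{\alpha+0.1}$ and $q^{\beta+0.1}$. Guess $n'$, $\alpha$ and $\beta$. It suffices to achieve $\sum_wQ_w(F)=\Omega(n')$.

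\medskip\noindent\emph{Case 1: $\alpha+\beta\ge d+1.1$.} Take $d+2$ consecutive blocks of $\lfloor n'/(d+2)\rfloor$ indices, and average the $Q_w$ over each block. Process each average as follows, starting with $r=d+1$. While some $(r-1)$-dimensional subspace of $\cP^*$ has undeleted mass more than $1/(8q)$ under the hyperplane marginal, delete it. If at least half of the mass is deleted, condition on the deleted part, decrease $r$ by one, and start again. Otherwise, condition on the undeleted part and stop.

The process stops with $r\ge1$, having conditioned on an event of probability at least $2^{-d-1}$. The final hyperplane marginal is supported on at most $8q$ subspaces of dimension $r$, and gives mass at most $1/(4q)$ to each subspace of smaller dimension. Two blocks end with the same $r$. Let $Q$ and $Q'$ be their final distributions, with $Q$ from the earlier block, and let $\mu$ be the point marginal of $Q$.

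Draw $m=40(d+1)q$ independent flags $(a_i,b_i)$ from $Q$. For $b'\in\cP^*$, let $T(b')$ be the span of $\{b_i:a_i\perp b'\}$. Let $F$ consist of the flags $(a',b')$ such that $b'$ lies in one of the at most $8q$ subspaces chosen for $Q'$, $\dim T(b')\ge r$, and $a'\in T(b')^\perp$. Then $|F|\le8q\cdot2q^{r-1}\cdot2q^{d-r}=32q^d$.

Take an independent $(a',b')\sim Q'$. By (\ref{eq:poor}), we have $\mu(b'^\perp)>1/(2q)$ except with probability $O(q^{d+1-\alpha-\beta})=o(1)$. For such $b'$, each sample increases $\dim T(b')$ with probability at least $1/(4q)$, as long as this dimension is below $r$. So by Markov's inequality, $\dim T(b')\ge r$ with probability at least $0.9$. Also $a'\in T(b')^\perp$ unless some sample forms a conflict with $(a',b')$, which has probability $O(m/(\lambda q))=o(1)$. Hence some outcome has $Q'(F)\ge1/2$, and so $\sum_wQ_w(F)=\Omega(n')$. Since $F$ is determined by $r$ and by $O(q)$ flags and subspaces, it can be guessed at cost $O(q\log q)$.

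\medskip\noindent\emph{Case 2: $\alpha+\beta\le d+1$.} Let $j$ be an integer nearest to $\alpha$. Call $a$ \emph{typical} at $w$ if $\mu_w(a)\ge q^{-\alpha-0.2}$, and call $b$ typical at $w$ if $\nu_w(b)\ge q^{-\beta-0.2}$. Typical elements have mass $1-o(1)$. For typical $a$, the distribution $Q_w(\cdot\mid a)$ on $\cP^*$ gives mass $O(Kq^{\alpha-j-0.8})=o(1)$ to each subspace of dimension at most $d-j$. For typical $b$, the distribution $Q_w(\cdot\mid b)$ on $\cP$ gives mass $O(Kq^{j-\alpha-0.8})=o(1)$ to each subspace of dimension at most $j-1$.

At each $w$ we label the typical elements by $j$-dimensional subspaces $E$ of $\cP$. Give $a$ the label $E$ if $Q_w(E^\perp\mid a)\ge2/3$, and give $b$ the label $E$ if $Q_w(E\mid b)\ge2/3$. By the preceding bounds, each element receives at most one label. Give every remaining typical element a private label, used nowhere else.

Each label class has mass $O(K/q)$. For private labels this holds because an element lies in at most $2q^{d-1}$ flags. If $a$ has label $E$, then the hyperplanes of $E^\perp$ in the support of $Q_w(\cdot\mid a)$ span $E^\perp$, so $a\in E$. These points therefore have total mass at most $\frac32Q_w(E\times E^\perp)=O(K/q)$. The argument for hyperplanes is dual.

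Let $u<w$, let $a$ be typical at $u$, and let $b'$ be typical at $w$. Draw $b\sim Q_u(\cdot\mid a)$ and $a'\sim Q_w(\cdot\mid b')$ independently, and suppose that $\Pr[a'\not\perp b]\le\zeta$, where $\zeta=1/(6d+6)$. We show that $a$ and $b'$ have the same label. The points $a'$ with $\Pr_b[a'\not\perp b]\le2\zeta$ have mass at least $1/2$, so $j$ of them are linearly independent. Their span $E$ has $Q_u(E^\perp\mid a)\ge1-2j\zeta\ge2/3$. The hyperplanes $b\in E^\perp$ with $\Pr_{a'}[a'\not\perp b]\le2\zeta$ then have mass at least $1/6$, so they contain a basis of $E^\perp$. Hence $Q_w(E\mid b')\ge2/3$, and both labels are $E$. It follows that for $u<w$,
\begin{equation}\label{eq:labels}
(\mu_u\times\nu_w)\{(a,b'):a\perp b',\text{ typical with different labels}\}\le\frac{\conf(Q_u,Q_w)}\zeta=O\Big(\frac\eta{\lambda q}\Big).
\end{equation}

Let $x_w$ be the least size of a set of $\mu_w$-mass at least $0.99$, and define $y_w$ likewise for $\nu_w$. By (\ref{eq:flags}), any product $A\times B$ with $|A||B|\le q^{d+1}/K^3$ has $Q_w$-mass $o(1)$. Therefore
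\begin{equation}\label{eq:xy}
x_wy_w>q^{d+1}/K^3,
\end{equation}
and the points with $\mu_w(a)>K^3y_w/q^{d+1}$ have mass at most $0.01+o(1)$. Define
\[
A_w=\{a\text{ typical}:\mu_w(a)\le K^3y_w/q^{d+1}\},\qquad A_w'=\{a\text{ typical}:\mu_w(a)\le1/x_w\}.
\]
Then $\mu_w(A_w)\ge0.98$, and $\mu_w(A_w')\ge0.009$ by the minimality of $x_w$. Define $B_w,B_w'\subseteq\cP^*$ dually.

Color the labels red and blue independently at random. By Chebyshev's inequality, with probability $1-O(n'K/q)$ each of these $4n'$ sets has at least $49\%$ of its mass in each color. Fix such a coloring. By (\ref{eq:labels}), we may apply (\ref{eq:product}) to $\mu_w$ and $\nu_{w+1}$ conditioned on the red part of $A_w'$ and the blue part of $B_{w+1}'$. This gives
\begin{equation}\label{eq:next}
x_wy_{w+1}=O(q^{d+1}).
\end{equation}

For $w<n'$, put $z_w=\log(x_{w+1}y_w/q^{d+1})$. By (\ref{eq:xy}) and (\ref{eq:next}), we have $z_w\ge-7\log K$, while
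\[
\sum_{w<n'}z_w=\sum_{w<n'}\log\frac{x_wy_{w+1}}{q^{d+1}}+\log\frac{x_{n'}y_1}{x_1y_{n'}}\le O(n'+\log q)=O(n'\log K).
\]
So for a suitable constant $C$, all but at most $n'/10$ of these indices satisfy $z_w\le C\log K$. Call such indices \emph{good}. Guess all the numbers $x_w,y_w$ at cost $O(\log^2q)$.

For good $w$, condition $\mu_w$ on the red part of $A_w$ and $\nu_{w+1}$ on the blue part of $B_{w+1}$. These two distributions are at most $3K^3y_w/q^{d+1}$ and $3K^3x_{w+1}/q^{d+1}$ respectively. Put
\[
K'=K^{C+7},\qquad\sigma_w=\frac{q^{d+1}}{3K^3y_w},\qquad\tau_w=\frac{q^{d+1}}{K'\sigma_w}\le\frac{q^{d+1}}{3K^3x_{w+1}}.
\]
By (\ref{eq:labels}), Lemma~\ref{lem:chain} applies to these pairs with $K'$ in place of $K$, at cost $O(\lambda q\log q\log K)$. Apply it again with red and blue exchanged, and take unions. For each good $w$ we obtain sets $U_w$ and $V_{w+1}$ with $\mu_w(U_w),\nu_{w+1}(V_{w+1})\ge0.97$ and
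\[
|U_w|\le K^{O(1)}q^{d+1}/y_w,\qquad|V_{w+1}|\le K^{O(1)}q^{d+1}/x_{w+1}.
\]

For at least $n'/2$ indices $w$, both $w-1$ and $w$ are good. For these, $Q_w(U_w\times V_w)\ge0.9$, and $U_w\times V_w$ contains at most $K^{O(1)}q^d$ flags by (\ref{eq:xy}) and (\ref{eq:flags}). Since $n'\le K$, we may take $F$ to be the union of these sets of flags.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $K=e^{26\Delta}\log q$. If $K>q^\delta$, let $\cC(\Delta)$ consist of the set of all flags. Otherwise, let $n$ and the cost $c$ be as in Lemma~\ref{lem:struct}. Classify the admissible sequences $(Q_w)$ by rounding the atoms of $\frac1n\sum_wQ_w$ down to multiples of $q^{-3d}$. There are at most $\exp(q^{2d})$ classes, and averages in the same class differ by $o(1)$ in total variation. With positive probability, $\lceil2q^{2d}e^c\rceil$ independent guesses include a correct one for a representative of every class. Discarding oversized guesses, we obtain a family $\cC(\Delta)$ with property 1 such that every admissible sequence has $\sum_wQ_w(F)\ge\theta_0n/2$ for some $F\in\cC(\Delta)$.

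Put $\theta=\theta_0/36$. Suppose that property 2 fails, and let $X$ be uniformly distributed on the sequences it counts. Let $\pi$ be an independent uniform permutation of $[\ell]$, and for $0\le j<\ell$ set
\[
\delta_j=\log(C_0q^d)-H(X_{\pi(j+1)}\mid\pi,X_{\pi(1)},\ldots,X_{\pi(j)}).
\]
These numbers are nonnegative and sum to at most $\Delta\ell$. By symmetry,
\[
\delta_{j+1}-\delta_j=I(X_{\pi(j+1)};X_{\pi(j+2)}\mid\pi,X_{\pi(1)},\ldots,X_{\pi(j)})\ge0.
\]
Thus $\delta_{\lfloor\ell/2\rfloor}\le2\Delta$, and $\delta_{j+1}-\delta_j\le5\Delta/\ell$ for some $j<\lfloor\ell/2\rfloor$. By Markov's inequality, we can fix $j$ positions and condition on their values so that, over the remaining positions, the average of $\log(C_0q^d)-H(X_u)$ is at most $6\Delta$ and the average of $I(X_u;X_v)$ over $u\ne v$ is at most $15\Delta/\ell$.

Let $P_u$ be the conditional law of $X_u$. At least $\ell/4$ of the remaining positions satisfy $\E\log(C_0q^dP_u(X_u))\le12\Delta$, and we keep only these. The negative part of this logarithm has expectation at most $|B_u|/(C_0q^d)\le1$. So the logarithm is at most $26\Delta$ with probability at least $1/2$. Conditioning $P_u$ on this event gives a distribution $P_u'\le K/q^d$ with $P_u'\le2P_u$ pointwise. Since $X$ is consistent, (\ref{eq:null}) gives
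\[
\sum_{u<v}\conf(P_u',P_v')\le4\sum_{u<v}I(X_u;X_v)\le30\Delta\ell.
\]

Form $2n$ consecutive blocks of $m=\lfloor\ell/(8n)\rfloor\ge\ell/(9n)$ kept positions, and let $Q_w$ be the average of the $P_u'$ over the $w$-th block. Then $\sum_{u<w}\conf(Q_u,Q_w)=O(\Delta n^2/\ell)$. Retain the $n$ blocks that contribute least to this sum. Any two of them have conflict probability $O(\Delta n/\ell)=O((\log q)/\ell)$, which is at most $\eta/(\lambda q)$ if $C_1$ is large. Hence some $F\in\cC(\Delta)$ has $\sum_wQ_w(F)\ge\theta_0n/2$. The expected number of terms of $X$ in $F$ is then at least $m\theta_0n/4\ge\theta\ell$, a contradiction.
\end{proof}

\subsection{The coloring}\label{sec:end}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $d_i=s_i-1$. Choose $C_0$, and then $C_1$ and $\theta$, to be valid for all $d_i$. Let $C_2$ be a sufficiently large constant. By Bertrand's postulate, for large $t$ there is a prime $q$ with
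\[
\frac t{3C_2}\le\lambda^2q\log q\le\frac t{C_2},\qquad\text{so that}\qquad q=\Theta\Big(\frac t{\log t\,(\log\log t)^2}\Big).
\]
Let $\Phi_i$ be the set of flags of $PG(d_i,q)$, and let $\cC_i(\Delta)$ be the corresponding families from Lemma~\ref{lem:main}. A \emph{word} is a sequence of elements of $\Phi_1\times\cdots\times\Phi_k$, and a \emph{subword} is any subsequence. A word has $k$ coordinate sequences, which we call its \emph{rows}, and it is \emph{consistent} if every row is.

A word of length $N$ defines a coloring of $K_N$. Give the pair $u<v$ the least color $i$ for which the $u$-th and $v$-th terms of row $i$ form a conflict, and color $k+1$ if there is no such $i$. Suppose that the flags $(a_1,b_1),\ldots,(a_m,b_m)$ of row $i$ come, in order, from a clique of color $i\le k$. Then $b_{u-1}$ contains $a_1,\ldots,a_{u-1}$ but not $a_u$, so $a_1,\ldots,a_m$ are linearly independent. They all lie on $b_m$, so $m\le d_i$. Thus there is no $K_{s_i}$ in color $i$. It remains to find a long word with no consistent subword of length $t$.

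Put $\Gamma=\prod_i(C_0q^{d_i})$. We will construct sets $\cE_\ell$ of words of length $\ell$, for $t/2\le\ell\le t$, such that
\begin{equation}\label{eq:E}
|\cE_\ell|\le e^{4kt}\Gamma^\ell
\end{equation}
and every consistent word of length $t$ has a subword in some $\cE_\ell$.

A \emph{$D$-system} consists, for each $i$, of a family of at most $e^{Dt}$ subsets of $\Phi_i$, each of size at most $q^{d_i}\exp(Dt/(C_0q\log q))$. It \emph{covers} a word if each row lies within a single member of the corresponding family. If $j_0=\lceil\log_2\log q\rceil\le2\lambda$, then the families $\{\Phi_i\}$ form a $2^{j_0}$-system which covers every word.

Consider the consistent words of length $\ell\le t$ covered by a $D$-system. We specify row $i$ by choosing a member of the $i$-th family containing it, the set $I_i$ from Lemma~\ref{lem:finger}, the terms on $I_i$, and then the other terms. There are at most $q^{d_i|I_i|}e^{Dt}$ choices for the terms on $I_i$. So the number of possibilities for row $i$ is at most
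\begin{equation}\label{eq:row}
2^te^{2Dt}(C_0q^{d_i})^\ell.
\end{equation}

For $D=2^{j_0},2^{j_0-1},\ldots,2$ in turn, we pass from a $D$-system to a $D/2$-system. Set
\[
\varepsilon=\frac1{20k}\Big(\frac1\lambda+\frac1D\Big).
\]
If $C_2$ is large, then $\varepsilon t\ge\max(C_0,C_1)\lambda q\log q$. Call a covered consistent word of length $\ell\in[t/2,t]$ \emph{stuck} if, for some $i$, there is a set $J$ of at least $\varepsilon t$ positions, disjoint from $I_i$, on which row $i$ has fewer than $\theta|J|$ terms in every member of $\cC_i(5kDt/|J|)$. For given $i$ and $J$, Lemma~\ref{lem:main} saves a factor $e^{5kDt}$ in the count (\ref{eq:row}). So the number of stuck words of length $\ell$ is at most
\[
k2^t(2^te^{2Dt})^ke^{-5kDt}\,\Gamma^\ell\le\Gamma^\ell.
\]
Put these words into $\cE_\ell$.

Now take a covered consistent word of such a length which is not stuck, and fix $i$. Let $J_0$ be the set of positions outside $I_i$. While $|J_j|\ge\varepsilon t$, put $\Delta_j=5kDt/|J_j|$ and choose $F_j\in\cC_i(\Delta_j)$ containing at least $\theta|J_j|$ of the terms of row $i$ on $J_j$. Remove those positions to form $J_{j+1}$. The union $F$ of the sets $F_j$ contains all but at most $2\varepsilon t$ terms of row $i$.

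The sizes $|J_j|$ decrease geometrically. So there are $O(\log(1/\varepsilon))=O(D)$ steps, and $\sum_j\Delta_j=O(D/\varepsilon)=O(D\lambda)$. Hence $\sum_j(\Delta_j+\lambda)=O(D\lambda)$. By Lemma~\ref{lem:main}, $|F|\le e^{O(D\lambda)}q^{d_i}$. Choosing first the sizes $|J_j|$ and then the sets $F_j$, we see that the number of possible sets $F$ is at most
\[
t^{O(D)}\exp\big(O(D\lambda^2q\log q)\big).
\]
These implicit constants do not depend on $C_2$. So if $C_2$ is large, the possible sets $F$, for $i=1,\ldots,k$, form a $D/2$-system. Each word under consideration is covered by it after the deletion of at most $2k\varepsilon t$ positions.

Over all stages, at most $(j_0/\lambda+1)t/10<t/2$ positions are deleted. Hence every consistent word of length $t$ has a subword of length at least $t/2$ which is either stuck at some stage or covered by the final $1$-system. Add to $\cE_\ell$ all consistent words of length $\ell$ covered by that system. By (\ref{eq:row}), we have $|\cE_\ell|\le(j_0+e^{3kt})\Gamma^\ell$, which gives (\ref{eq:E}).

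Finally, take a uniformly random word of length $N$. Since $|\Phi_i|\ge q^{2d_i-1}$ and $\sum_i(d_i-1)=S$, the expected number of its subwords lying in $\bigcup_\ell\cE_\ell$ is at most
\[
\sum_{t/2\le\ell\le t}\binom N\ell e^{4kt}\Big(\frac{C_0^k}{q^S}\Big)^\ell\le\sum_{\ell\ge t/2}\Big(\frac{2e^{8k+1}C_0^kN}{tq^S}\Big)^\ell.
\]
This is less than $1$ when $N=\lfloor ctq^S\rfloor$ for a small constant $c>0$. So some word of length $N$ has no consistent subword of length $t$, and
\[
r(s_1,\ldots,s_k,t)>N=\Omega\Big(\frac{t^{S+1}}{\log^St\,(\log\log t)^{2S}}\Big).\qedhere
\]
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:finger}}

This is a version of the marking argument in \cite{Br}.

\begin{proof}[Proof of Lemma~\ref{lem:finger}]
Write $X_i=(a_i,b_i)$. We read the sequence from left to right, starting with $I=\emptyset$. For $y\in\cP^*$, let $T(y)$ be the span of $\{b_i:i\in I,\ a_i\perp y\}$, and let $Z_r=\{y:\dim T(y)\le r\}$.

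Let $(a,b)$ be the next flag, and put $r=\dim T(b)$. Consistency gives $a\in T(b)^\perp$, so $r\le d$. Add the current position to $I$ if at least $|Z_r|/(4q)$ elements $y\in Z_r$ satisfy $a\perp y$ and $b\notin T(y)$.

The potential $\Psi_r=\sum_y\max(r+1-\dim T(y),0)$ never increases and is at most $(d+1)|Z_r|$. It is at least $1$ just before an addition with this value of $r$, and that addition multiplies it by at most $1-1/(4(d+1)q)$. Initially $\Psi_r=O(q^d)$, so $|I|=O(q\log q)$.

It remains to count, for given $T$ and $r$, the flags $(a,b)$ with $\dim T(b)=r$ and $a\in T(b)^\perp$ which would not be added. Each of them has either $|Z_r\cap a^\perp|\le|Z_r|/(2q)$, or $b\in T(y)$ for more than $|Z_r|/(4q)$ elements $y\in Z_r$. In the first case, (\ref{eq:poor}) leaves at most $5q^{d+1}/|Z_r|$ choices of $a$, and $b\in Z_r\cap a^\perp$. This gives at most $3q^d$ flags. In the second case, double counting leaves at most $4q\cdot2q^{r-1}$ choices of $b$, each with at most $2q^{d-r}$ choices of $a$. This gives at most $16q^d$ flags. Summing over $r$ finishes the proof.
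\end{proof}

\section{Proofs of Lemmas~\ref{lem:cut} and~\ref{lem:transfer}}\label{apx:sample}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
The number of samples through $a$ is Poisson with mean $m\nu(a^\perp)$, so the first two parts follow from Chernoff's bound. For the third, fix $L$, and for each $a\in L$ count only the samples in $a^\perp\setminus L^\perp$. These sets are disjoint, so the counts are independent. If $\nu(a^\perp)>c/q$, the count has mean at least $3cm/(4q)$, and so it is at most $cm/(2q)$ with probability at most $\rho$. Hence the probability that more than $3\rho q$ such points survive is $e^{-\Omega(\rho q)}$. A union bound over the $q^{O(1)}$ lines completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Apply Lemma~\ref{lem:cut} to $\nu'=\nu(\cdot\mid V)\le1/(\gamma\tau)$, with $c=1/2$ and $\rho=G^{-3}$, and let $U'$ be the set of survivors in $U$. By (G3), the samples cost $O(q\log G\log(R/\gamma))$.

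By (\ref{eq:poor}), at most $5q^{d+1}/(\gamma\tau)$ points have $\nu'(a^\perp)\le1/(2q)$. The expected number of other points in $U'$ is at most $G^{-2}q^{d+1}/\tau$. So the size bound holds with probability $1-o(1)$.

For each $\xi$, the points with $\nu'(a^\perp)>1/(8q)$ have $\xi$-mass at most $8q\inc(\xi,\nu)/\gamma$. The expected $\xi$-mass of the other points that fail to survive is at most $\rho\le\log^{-3}q$. By Markov's inequality and a union bound, with probability $1-o(1)$ this mass is at most $1/\log q$ for every $\xi$.
\end{proof}

\end{document}
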